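\documentclass{amsproc}
\usepackage{amsmath,amssymb,enumerate}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\ve{\varepsilon}
\def\de{\delta}
\def\la{\lambda}
\newcommand{\nil}{\mathrm{Nil}_3}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{An Alexandrov theorem in the Heisenberg space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact embedded surface of constant mean curvature $H$ in the
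Heisenberg space $\nil(\tau)$ is a rotational sphere whenever $2H^2\geq\tau^2$.
The same holds for Alexandrov embedded surfaces. No assumption is made on the
genus, the stability or the symmetries of the surface.
\end{abstract}
\maketitle

\section{Introduction.}

A compact surface of constant mean curvature can be recognized as a standard
sphere either from its embeddedness or from its topology. The basic results in
these two directions are the following, see \cite{al,mmpr1,mmpr2}. All surfaces
in this paper are connected.

\begin{theorem}[Alexandrov]\label{alex}
A compact embedded surface of constant mean curvature in $\R^3$, in
$\mathbb{H}^3$ or in an open hemisphere of $\mathbb{S}^3$ is a round sphere.
\end{theorem}

\begin{theorem}[Meeks-Mira-P\'erez-Ros]\label{hopf}
Two immersed spheres with the same constant mean curvature in a simply connected
homogeneous three-manifold differ by an ambient isometry.
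\end{theorem}

After Theorem~\ref{hopf}, extending Theorem~\ref{alex} to a homogeneous
three-manifold amounts to proving that its compact embedded surfaces of constant
mean curvature have genus zero. This is conjectured for every homogeneous
manifold diffeomorphic to $\R^3$ \cite[Conjecture~13.8]{mpt}. It is known when
there are enough reflections to apply the method of moving planes, as in
$\mathbb{H}^2\times\R$ or in $\mathrm{Sol}_3$ with its standard metric
(see~\cite{dm}).

The simplest space without reflections is the Heisenberg space $\nil(\tau)$,
$\tau>0$, which is $\R^3$ with the metric
\[
dx_1^2+dx_2^2+\bigl(dx_3+\tau(x_2\,dx_1-x_1\,dx_2)\bigr)^2 .
\]
For each $H>0$ it contains an embedded rotational sphere $S_H$ of constant mean
curvature $H$ \cite{to}, which is unique among immersed spheres \cite{ar}.
Fern\'andez and Mira \cite[Section~4.5]{fm} list among the major open problems
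of the theory the conjecture that these are the only compact embedded surfaces
of constant mean curvature in $\nil(\tau)$; see also \cite{bu}. We prove this
conjecture in an explicit range of values of $H$.

We say that a compact immersed surface $\Sigma$ is \emph{Alexandrov embedded} if
its immersion extends to an isometric immersion of a compact connected
three-manifold $\Omega$ with $\partial\Omega=\Sigma$, and the mean curvature
vector of $\Sigma$ points into $\Omega$. Comparison with vertical planes shows
that compact embedded surfaces of constant mean curvature have this property.

\begin{theorem}\label{main}
Let $\Sigma$ be a compact, Alexandrov embedded surface in $\nil(\tau)$ with
constant mean curvature $H\geq\tau/\sqrt2$. Then $\Sigma$ is a left translation
of the rotational sphere $S_H$.
\end{theorem}

The next consequence has no hypothesis on the value of $H$, and can be compared
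with the hemisphere case of Theorem~\ref{alex}.

\begin{corollary}\label{cyl}
A compact embedded surface of constant mean curvature contained in a solid
vertical cylinder of radius $\sqrt2/\tau$ in $\nil(\tau)$ is a rotational sphere.
\end{corollary}

Theorem~\ref{main} falls short of the whole conjecture. The range
$0<H<\tau/\sqrt2$ remains open, and Remark~\ref{limit} shows that our argument
breaks down for small $H$. On the other hand, the proof is not a perturbation of
the Euclidean case, and it covers spheres that are far from round: the Gaussian
curvature of $S_H$ at its poles is $H^2-3\tau^2$, which equals $-5H^2$ at the
end of our range.

The closest earlier results are the following. Espinar and Mira \cite{em} proved,
for all $H$, that compact weakly stable surfaces of constant mean curvature in
$\nil(\tau)$ are rotational spheres, and thereby solved the isoperimetric problem
in this space. Ritor\'e and Rosales \cite{rr} obtained an Alexandrov theorem for
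$C^2$ surfaces in the sub-Riemannian Heisenberg group, using that such surfaces
are ruled by geodesics. Liu and Ma \cite{lm} constructed embedded tori of constant
mean curvature in hemispheres of certain Berger spheres.

Our approach is modelled on the proof of Theorem~\ref{alex} by Montiel and Ros
\cite{mr}, which combines the Minkowski formula with the inequality of Heintze
and Karcher \cite{hk}, and on its anisotropic version \cite{hlmg}. One stage of
our construction shortens vertical chords and is close in spirit to continuous
Steiner symmetrization \cite{br}. We also use the center of the tangent sphere.
In $\R^3$ this center describes Bonnet's parallel surface, and a sub-Riemannian
version of it appears in the stability theorem of Chen, Kao and Lien \cite{ckl}.

The proof runs as follows. Let $\nu$ be the vertical component of the unit normal
of $\Sigma$. The dilations of the Heisenberg group give the Minkowski formula
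$\int_\Sigma(3-\nu^2)=8H\Vol(\Omega)$, so it suffices to show that the left-hand
side is strictly larger when $\Sigma$ is not a sphere. To do this we replace the
distance to $\Sigma$ by the arrival time $f$ of a front whose speed depends on
time and on the normal direction, and under which $S_H$ shrinks to a point. From
$f$ and $df$ we build a vector field $Y$ on $\Omega$ with three properties:
\begin{enumerate}[(1)]
\item its normal component along $\Sigma$ is $(3-\nu^2)/(8H)$;
\item its divergence is at least one wherever $f$ is smooth;
\item its jumps across the cut locus add a non-negative measure to its divergence.
\end{enumerate}
The divergence theorem then gives the inequality, and equality forces $\Sigma$ to
be a sphere. The front and the vector field are given by explicit formulas in
Sections~\ref{sec:model} and~\ref{sec:field}. The function $f$ is studied in
Section~\ref{sec:time}, and the proof is completed in Section~\ref{sec:proof}.

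\section{Background material on the Heisenberg space.}\label{sec:background}

\subsection{Normalization.}
With $x=x_1+ix_2$ and $z=x_3/\tau$, the space $\nil(\tau)$ is the Lie group
$X=\C\times\R$ with product $(x,z)(x',z')=(x+x',z+z'+\im(\bar xx'))$ and left
invariant metric
\[
|dx|^2+\tau^2\theta^2,\qquad \theta=dz-\im(\bar x\,dx).
\]
Multiplying the metric by $H^2$ and applying the automorphism
$(x,z)\mapsto(Hx,H^2z)$ changes $(H,\tau)$ into $(1,\tau/H)$. Hence \emph{we will
assume from now on that}
\[
H=1,\qquad \tau=1/\ve,\qquad \ve^2\geq 1/2 .
\]

Vectors and covectors will always be written in left invariant components. Thus
$V=(V_h,V_3)=(dx(V),\theta(V))$, and $P=(h,k)$ stands for
$\re(\bar h\,dx)+k\theta$. Left invariant vector fields have zero divergence. The
right invariant 1-forms are
\begin{equation}\label{right}
\mu=(n+2ikx,\,k),\qquad (n,k)\in\C\times\R\ \text{ constant},
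\end{equation}
and we call $(n,k)$ the \emph{momentum} of $\mu$. The rotations
$(x,z)\mapsto(e^{i\alpha}x,z)$ and the map $\iota(x,z)=(\bar x,-z)$ are isometric
automorphisms, and all our constructions commute with them. Since $\iota$ changes
the sign of $\nu$, it will be enough to compute where $\nu>0$.

We write $\partial\phi$ for the Jacobian matrix of a planar map $\phi$, and $\adj$
for the adjugate, which is linear on $2\times2$ matrices. If $\phi=\phi(n)$
commutes with rotations and $s=|n|$, then
\begin{equation}\label{equiv}
\det\partial\phi=\frac1{2s}\,\frac{d|\phi|^2}{ds}.
\end{equation}

\subsection{Surfaces of mean curvature one.}
Let $\Sigma=\partial\Omega$ be as in Theorem~\ref{main}, with outer unit normal
$N$. Being a solution of an analytic elliptic equation, $\Sigma$ is real analytic.

\begin{lemma}[Minkowski formula]\label{mink}
$\int_\Sigma(3-\nu^2)=8\Vol(\Omega)$.
\end{lemma}

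\begin{proof}
Let $Z$ be the generator of the dilations $(x,z)\mapsto(e^tx,e^{2t}z)$. The Lie
derivative of the metric along $Z$ is $2|dx|^2+4\tau^2\theta^2$. So $\dv Z=4$ and
$\dv_\Sigma Z=3-\nu^2$, while
$\int_\Sigma\dv_\Sigma Z=2\int_\Sigma\langle Z,N\rangle=2\int_\Omega\dv Z$.
\end{proof}

Where $\nu>0$, the surface is locally a graph $z=U(x)$ with $\Omega$ below it. Its
outer conormal is a positive multiple of $dz-dU=(g,1)$, where $g=ix-\nabla U$. We
call $g$ the \emph{slope}, and we put $W=\sqrt{|g|^2+\ve^2}$. Then $\nu=\ve/W$, the
horizontal part of $N$ is $g/W$, and in the $x$-plane we have
\begin{equation}\label{cmc}
\curl g=2,\qquad \dv(g/W)=2 .
\end{equation}

The sphere $S=S_1$ centered at the identity $e$ is given by
\begin{equation}\label{sphere}
|x|^2=(1+\ve^2)\cos^2\de-\ve^2,\qquad z=\tfrac12(1+\ve^2)(\de+\sin\de\cos\de),
\end{equation}
with $|\de|\leq\arctan(1/\ve)$. Indeed, for $\de>0$ these formulas give
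$W=\cot\de$ and $g=(W+i)x$, which solves \eqref{cmc}.

On the part of $\Sigma$ where $\nu>0$, define
\[
c=x-\frac{g}{W+i},\qquad n=\frac{W-i}{W+i}\,g .
\]
Thus $c$ is the horizontal coordinate of the center of the left translation of $S$
that is tangent to $\Sigma$ at the given point, and $(n,1)$ is the momentum of the
conormal of $S$ at its point of slope $g$. For $n\neq0$, let $G$ be the symmetric
matrix with eigenvalue $W^2$ on $n$ and eigenvalue $\ve^2$ on $in$. Item~(2) below
extends Bonnet's theorem on parallel surfaces.

\begin{lemma}\label{center}
Consider $c$ and $n$ as functions of $x$. Then:
\begin{enumerate}[(1)]
\item $\det\partial c\leq0$. If equality holds on a non-empty open set, then
$\Sigma$ is a left translation of $S$.
\item $\tr(G\,\partial c\,\adj\partial n)=-2W^3\det\partial c$ wherever $g\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\partial g$, and let $M_0$ be the corresponding matrix for $S$ at the point
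with the same slope. Then $\partial c=M_0^{-1}(M_0-M)$, and $\det M_0>0$ by
\eqref{equiv}. By \eqref{cmc}, $M_0-M$ is symmetric and its product with the
positive definite matrix $\partial(g/W)/\partial g$ has zero trace. So
$\det(M_0-M)\leq0$, with equality only if $M=M_0$. If equality holds on an open
disk, then $c$ is constant there, and $\Sigma$ has the same slope as a left
translation of $S$. After a vertical translation the two surfaces share an open
piece, and (1) follows by analyticity.

Put $\eta=g/(W+i)$, so that $x=c+\eta$, $g/W=\eta+i\eta/W$ and
$n/W=\eta-i\eta/W$. By \eqref{cmc}, the form
\[
\im\bigl((\bar x-\bar g/W)\,dx\bigr)=\im\bigl(\bar c\,(dc+d\eta)\bigr)
+\tfrac1W\re\bigl(\bar\eta\,(dc+d\eta)\bigr)
\]
is closed. The form $\re(\bar\eta\,d\eta)/W$ is closed because $|\eta|$ is a
function of $W$, and $\im(\bar c\,d\eta)-\im(\bar\eta\,dc)$ is exact. Therefore
$\im((\bar c+\bar n/W)\,dc)$ is closed, which means that
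\[
2\det\partial c+\tr\bigl(\partial(n/W)\adj\partial c\bigr)=0 .
\]
Since $\partial(n/W)=W^{-3}(\adj G)\,\partial n$, and since a $2\times2$ matrix
and its adjugate have the same trace, this is (2).
\end{proof}

\section{A front that shrinks the sphere to a point.}\label{sec:model}

For $|\de|<\pi/2$ define
\[
u=\tan\de,\qquad m=\tfrac13\cos^{2/3}\de\int_0^\de\cos^{-2/3}\phi\,d\phi,
\qquad D=1+mu .
\]
Primes will denote derivatives with respect to $\de$. The function $m$ is odd and
satisfies $m'=(1-2mu)/3$. Moreover,
\begin{equation}\label{mbound}
0\leq m\leq\frac{u}{3+u^2}\qquad\text{for }0\leq u\leq\sqrt2,
\end{equation}
because $\tilde m=u/(3+u^2)$ satisfies
$\tilde m'-(1-2\tilde mu)/3=\frac{2u^2(3-u^2)}{3(3+u^2)^2}\geq0$. In particular,
$mu\leq2/5$ in this range, and there $m$ and $D$ are increasing.

Define $T$ by $e^{2T}=1+\ve^{-2}$. For $t\in[0,T]$, define $\de(t)\geq0$ by
\[
\cos\de(t)=\max\{e^{-3t},\,e^{-3(T-t)/2}\}.
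\]
The \emph{belt} at time $t$ is the rotational surface given, for
$|\de|\leq\de(t)$, by
\begin{equation}\label{belt}
R:=|x|^2=\la\cos^2\de-\ve^2,\qquad z=\tfrac\la2(m+\sin\de\cos\de),\qquad
\la=\frac{(1+\ve^2)e^{-2t}}{\cos^{2/3}\de}.
\end{equation}
The restriction $|\de|\leq\de(t)$ says precisely that $\la\leq1+\ve^2$ and
$R\geq0$. Put
\[
\sigma=\frac{R}{R+\ve^2}=1-\frac{\ve^2(1+u^2)}{\la},\qquad q=\sqrt{\la-\ve^2}.
\]
As $\ve^2/\la\geq1/3$, on every belt we have
\begin{equation}\label{range}
u^2\leq2,\qquad 0\leq\sigma\leq(2-u^2)/3 .
\end{equation}
Differentiation at fixed $t$ gives
\begin{equation}\label{table}
\begin{gathered}
\la'=\tfrac23u\la,\qquad (\la m)'=\tfrac13\la,\qquad D'=m+\tfrac13uD,\qquad
\sigma'=-\tfrac43u(1-\sigma),\\
R'=-\tfrac43u(R+\ve^2),\qquad z'=\tfrac23(R+\ve^2).
\end{gathered}
\end{equation}

\begin{definition}
For $t\geq T/3$ the belt closes up on the $z$-axis, and we denote it by $L_t$. For
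$t<T/3$, we have $\la=1+\ve^2$ on the boundary of the belt. In this case $L_t$ is
the union of the belt and two \emph{caps}. The upper cap is the part
$\{\de\geq\de(t)\}$ of the sphere \eqref{sphere}, translated downwards by
\[
\ell(t)=\tfrac12(1+\ve^2)\bigl(\de(t)-m(\de(t))\bigr),
\]
and the lower cap is its image under $\iota$.
\end{definition}

Thus $L_0=S$ and $L_T=\{e\}$. Near an interior point of a belt or of a cap, with
$0<t<T$, the surfaces $L_t$ are the level sets of an analytic function $f_0=t$. On
the belts this holds because
\begin{equation}\label{zeta}
\zeta:=\frac z{R+\ve^2}=\frac{uD+m}2\qquad\text{satisfies}\qquad
\zeta'=\tfrac23D(1+u^2)>0,
\end{equation}
so that $\de$, $\la$ and $t$ are analytic functions of $(x,z)$. By \eqref{belt}
and \eqref{table}, we have $u\,dz+\frac12dR=-\la D\,dt$. That is,
\begin{equation}\label{Pbelt}
-df_0=\frac1{\la D}\bigl((1+iu)x,\;u\bigr)\qquad\text{on the belts}.
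\end{equation}

\emph{In all formulas concerning the upper cap, the letters $u,m,D,\la$ will denote
their values at $\de=\de(t)$.} Since $d\de(t)/dt=3/u$ and $1-m'=2D/3$, we get
$d\ell/dt=\la D/u$. Hence
\begin{equation}\label{Pcap}
-df_0=\frac{u}{\la D}\,(g,1),\qquad \ve\leq W\leq 1/u,\qquad\text{on the upper cap}.
\end{equation}
The two expressions agree where the belt meets the cap.

On the upper half of a belt, the slope $g$ and the momentum $(n,1)$ of the
conormal satisfy
\begin{equation}\label{slope}
g=(\cot\de+i)x,\quad n=(\cot\de-i)x,\quad s:=|g|=|n|=\frac{\sqrt R}{\sin\de},
\quad W=q\cot\de .
\end{equation}
For $0<\de<\de(t)$ we have $s'<0$, and \eqref{table} gives
\begin{equation}\label{signs}
0<q<1,\qquad \frac{dR}{ds}>0,\qquad \frac{dq}{ds}<0 .
\end{equation}
Along a meridian of $L_t$, $t<T$, the function $s$ decreases strictly from
$\infty$ at the equator to $0$ at the pole. Consequently, for each non-zero right
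invariant 1-form $\mu$ there is exactly one point $\xi_t(\mu)\in L_t$ where the
outer conormal is a positive multiple of $\mu$. With $\xi_T=e$, the map $\xi$ is
continuous. We call the curves $t\mapsto\xi_t(\mu)$ and their left translations
\emph{rays}. The ray with momentum $(n,1)$ moves vertically with the upper cap
until $\tan\de(t)=1/W$, and afterwards it stays on the belts.

For $0<t<T$, let $\Pi_t\subset\C\times\R$ be the set of values of $-df_0$ along
$L_t$, and let
\[
K_t=\{V:\ P(V)\leq1\ \text{ for all }P\in\Pi_t\}.
\]

\begin{lemma}\label{convex}
The following hold for $0<t<T$.
\begin{enumerate}[(1)]
\item $\Pi_t$ bounds a convex body that is invariant under rotations and under
$k\mapsto-k$. It is analytic, except along two circles if $t<T/3$, and possibly at
its poles if $t=T/3$.
\item The sets $K_t$ contain a fixed ball around the origin. For each $t_1<T$ there
is a constant $C$ such that $|V|\leq C/\sqrt t$ if $V\in K_t$ and $t\leq t_1$.
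\item For all but finitely many $t$, the vector $-\frac{d}{dt}\xi_t(\mu)$ is the
unique point of $K_t$ that maximizes the covector $\mu_{\xi_t(\mu)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the points of $\Pi_t$ as $(\rho e^{i\alpha},k)$. By \eqref{Pcap}, the caps
contribute two horizontal disks. On the belt, \eqref{Pbelt} and \eqref{table} give
\begin{equation}\label{rhok}
\rho=\frac1D\sqrt{\frac\sigma\la},\qquad k=\frac u{\la D},\qquad
\frac{\rho'}\rho=-\frac{2u}{3\sigma}-\frac mD,\qquad k'=\frac1{\la D^2}.
\end{equation}
Hence
\[
-\frac{d\rho}{dk}=\sqrt\la\,\Bigl(\frac{2uD}{3\sqrt\sigma}+m\sqrt\sigma\Bigr).
\]
For $\de>0$ the bracket is a decreasing function of $\sigma$, because
$m\leq u/3$. Also $\la,u,D,m$ increase with $\de$, while $\sigma$ decreases. So
$\rho$ is an even concave function of $k$. Near the poles, $x$ is an analytic
coordinate on $\Pi_t$ if $t\neq T/3$. This proves (1).

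The functions $\rho$ and $k$ are uniformly bounded. For $t\leq t_1$, the equatorial
radius of $\Pi_t$ is bounded away from zero and its height is at least a positive
constant times $\sqrt t$. This proves (2).

Item (3) is clear from \eqref{Pcap} while the ray is inside a cap. On the belts,
let $\Phi(t,\cdot)$ be the norm with unit sphere $\Pi_t$, so that
$\Phi(f_0,-df_0)=1$. The unique maximizer of $-df_0$ in $K_t$ is
$V=\partial\Phi/\partial P$, and $Vf_0=-1$. A right invariant vector field $E$
commutes with the left invariant ones. Applying $E$ to the equation, we therefore
get $V(Ef_0)=\Phi_t\,Ef_0$. So along an integral curve of $-V$, the function $f_0$
grows at unit rate and $-df_0$ remains a positive multiple of a fixed right
invariant form. These integral curves are thus the curves $\xi_t(\mu)$.
\end{proof}

\section{A monotone vector field.}\label{sec:field}

We assign a vector $Y(t,P)$ to each $P=(h,k)\in\Pi_t$. On the part of $\Pi_t$ that
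comes from the belt, let
\begin{equation}\label{Ybelt}
Y_h=\frac{3\la}8(1-2im)\,h,\qquad
Y_3=\frac{3\sigma\la m}{8D}+\frac{\ve^2u-\la m}4 .
\end{equation}
On the upper disk, where $P$ is given by \eqref{Pcap}, let
\begin{equation}\label{Ycap}
Y_h=\frac3{8D}\Bigl(\frac1W-2imu\Bigr)g,\qquad
Y_3=\frac{3mu}{8D}\Bigl(W-\frac{\ve^2}W\Bigr)+\frac{\ve^2}{4W}-\frac{\la m}4 .
\end{equation}
On the lower disk, $Y$ is defined by means of $\iota$. On the boundary of the upper
disk we have $W=1/u$ and $\sigma\la=1-\ve^2u^2$, so the two definitions agree. The
map $Y$ is continuous and bounded.

\begin{proposition}\label{monotone}
For all $P,\tilde P\in\Pi_t$,
\[
(P-\tilde P)\bigl(Y(t,P)-Y(t,\tilde P)\bigr)\geq0 .
\]
The inequality is strict if $P$ and $\tilde P$ lie on opposite disks.
\end{proposition}

\begin{proof}
Write $P=(\rho e^{i\alpha},k)$ and $Y_h=(a+ib)\rho e^{i\alpha}$. On the belt,
\[
a=3\la/8,\qquad b=-3\la m/4,\qquad b'=-\la/4 .
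\]
On the upper disk, $a=3\la/(8uW)$ and $b$ is constant.

From the equator to either pole, $a$ increases while $\rho$ and $a\rho$ decrease.
For $a\rho$ this follows on the disk from $a\rho=3|g|/(8DW)$, and on the belt from
\begin{equation}\label{arho}
\frac{(a\rho)'}{a\rho}=-\frac{2u(1-\sigma)}{3\sigma}-\frac mD .
\end{equation}
In particular, $w=\rho/\sqrt a$ decreases from the equator to either pole. We
denote values at the equator by a subscript $0$.

\medskip
{\bf Step 1:} \emph{On the belt, $Y_3'k'>\frac14w_0w\,(b')^2$.}

\smallskip
By \eqref{table} and the identity $\ve^2(1+u^2)=\la(1-\sigma)$,
\begin{equation}\label{Y3}
\frac{24\,Y_3'}\la=(1-\sigma)\Bigl(4-\frac{12mu}D\Bigr)
+\sigma\Bigl(1-\frac{6mu}D-\frac{9m^2}{D^2}\Bigr).
\end{equation}
By \eqref{rhok}, the claim is that this quantity exceeds
$\sqrt{\sigma\sigma_0}\,D\la/\la_0$. By symmetry we may assume $\de\geq0$. Put
$v=u^2\in[0,2]$ and $j=3+2v$. From \eqref{mbound} we get $m/D\leq u/j$ and
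$D\leq j/(3+v)$. Using also \eqref{range},
\[
\frac{24\,Y_3'}\la\geq\frac{(12-4v)j-27\sigma(1+v)}{j^2}
\geq\frac{18+3v+v^2}{j^2}=\frac{j^2+63}{4j^2}.
\]
On the other hand, $\sigma_0\leq2/3$ and $\la/\la_0=(1+v)^{1/3}\leq(3+v)/3$, so
\[
\sqrt{\sigma\sigma_0}\,\frac{D\la}{\la_0}\leq\frac{j\sqrt{7-j}}9\leq\frac{j(8-j)}{18}.
\]
Step 1 now follows from
\[
9(j^2+63)-2j^3(8-j)=2(j^2-4j-9)^2+(13j^2-144j+405)>0,
\]
where the last quadratic polynomial has negative discriminant.

\medskip
{\bf Step 2:} \emph{Along a meridian of $\Pi_t$, both $k$ and $Y_3$ are
non-decreasing from the south pole to the north pole.}

\smallskip
On the belt this follows from \eqref{rhok} and Step 1. On the upper disk, $k$ is
constant, $W$ decreases towards the pole, and $\ve^2/W^2\geq v/2$. Since
$mu\leq v/(3+v)$,
\[
8D\,\frac{dY_3}{dW}=3mu-(2-mu)\frac{\ve^2}{W^2}\leq mu\,\frac{6+v}2-v\leq0 .
\]
The lower disk is symmetric.

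\medskip
{\bf Step 3:} \emph{Conclusion.}

\smallskip
Let $\Delta$ denote the difference of values at $P$ and $\tilde P$. The expression
in the statement equals
\[
\Delta(a\rho)\,\Delta\rho+\Delta Y_3\,\Delta k
+\rho\tilde\rho\,\bigl[(a+\tilde a)(1-\cos\Delta\alpha)+\Delta b\,\sin\Delta\alpha\bigr].
\]
The first term is non-negative. The last one is at least
\[
-\frac{\rho\tilde\rho\,(\Delta b)^2}{2(a+\tilde a)}\geq-\frac14w\tilde w\,(\Delta b)^2 .
\]
Let $I$ be the part of the meridian between the parallels of $P$ and $\tilde P$
that lies in the belt. By the monotonicity of $w$, we have
$w\tilde w\leq w_0\,w(\de)$ for every $\de\in I$. Steps 1 and 2 and the
Cauchy-Schwarz inequality give
\[
\frac14w\tilde w\,(\Delta b)^2
\leq\Bigl(\int_I\tfrac12\sqrt{w_0w(\de)}\,|b'|\,d\de\Bigr)^2
\leq\Bigl(\int_I\sqrt{Y_3'k'}\,d\de\Bigr)^2\leq\Delta Y_3\,\Delta k .
\]
The middle inequality is strict if $I$ has positive length.
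\end{proof}

The next lemma contains the two identities for which the belts and the map $Y$
were designed.

\begin{lemma}\label{ident}
In the interior of the belts:
\begin{enumerate}[(1)]
\item The vector field $Y_0=Y(f_0,-df_0)$ has divergence one.
\item Fix $t$ and parameterize $\Pi_t$ by $L_t$. At points with $\de>0$ and $x\neq0$,
the quadratic form $dP(dY)$ is a positive multiple of $\langle G\,dx,dx\rangle$,
where $G$ is the matrix of Lemma~\ref{center} for the vector $n$ in \eqref{slope}.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(Y_0)_h=\frac3{8D}(1-2im)(1+iu)x$, $\sigma\la=R(1+u^2)$ and
$\la m=2z-(R+\ve^2)u$. Therefore
\[
dR(Y_0)=\frac{3R}4\Bigl(2-\frac1D\Bigr),\qquad
dz(Y_0)=\frac{(R+\ve^2)u-z}2+\frac R8\Bigl(u-\frac{3m}D\Bigr).
\]
By \eqref{zeta}, $u$ is a function of $\zeta$ with $du/d\zeta=3/(2D)$. Setting
$\Psi(R,z)=\frac R2\bigl((R+\ve^2)u-3z\bigr)$, we find $dR(Y_0)=-\Psi_z$ and
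$dz(Y_0)=z+\Psi_R$. As $Y_0$ is rotationally invariant, its divergence is
$\partial_R(dR(Y_0))+\partial_z(dz(Y_0))=1$.

For (2), in the notation of the previous proof,
\[
dP(dY)=a\rho^2d\alpha^2+b'\rho^2\,d\alpha\,d\de+\bigl((a\rho)'\rho'+Y_3'k'\bigr)d\de^2 .
\]
Here $b'=-2a/3$ and $Y_3'k'/(a\rho^2)=8Y_3'/(3\sigma\la)$. When we substitute
\eqref{rhok}, \eqref{arho} and \eqref{Y3}, the function $m$ disappears and we
obtain $dP(dY)=a\rho^2\mathcal{Q}$, with
\[
\mathcal{Q}=d\alpha^2-\frac23\,d\alpha\,d\de
+\Bigl(\frac{4(\sigma+(1-\sigma)u^2)}{9\sigma^2}-\frac13\Bigr)d\de^2 .
\]
Let $\vartheta=\arg x$. By \eqref{slope}, $\alpha=\vartheta+\de$ and
$\arg n=\vartheta-\de$. By \eqref{table}, $d\log|x|=-\frac{2u}{3\sigma}d\de$. So the
components of $dx$ along $n/s$ and $in/s$ are
\[
-\sqrt R\,\sin\de\Bigl(d\vartheta+\frac2{3\sigma}d\de\Bigr),\qquad
\sqrt R\,\cos\de\Bigl(d\vartheta-\frac{2u^2}{3\sigma}d\de\Bigr).
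\]
Using $W\sin\de=q\cos\de$ together with
\[
q^2+\ve^2=\la,\qquad q^2-\ve^2u^2=\la\sigma,\qquad
q^2+\ve^2u^4=\la(\sigma+(1-\sigma)u^2),
\]
we conclude that $\langle G\,dx,dx\rangle=R\la\cos^2\de\;\mathcal{Q}$.
\end{proof}

\section{The arrival time of the front.}\label{sec:time}

\emph{In this section we assume that $\Sigma$ is not a left translation of $S$.}
Extend the immersion of $\Omega$ to an open manifold $\Omega'\supset\Omega$, and
pull back to $\Omega'$ all the local structures of $X$. A curve of $X$ that is
uniformly close to the image of a compact curve of $\Omega'$ has a unique nearby
lift, and we will not distinguish between the two. If $\Sigma$ is embedded, we
simply take $\Omega'=X$.

\begin{definition}
An absolutely continuous curve $\gamma\colon[0,t]\to\Omega'$, $t<T$, is
\emph{admissible} if $-\dot\gamma(r)\in K_r$ for almost every $r$. For
$y\in\Omega$, let $f(y)$ be the infimum of the numbers $t$ for which some admissible
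curve $\gamma\colon[0,t]\to\Omega$ goes from $\Sigma$ to $y$. If there is no such
curve, let $f(y)=T$.
\end{definition}

By item~(2) of Lemma~\ref{convex}, $f$ is Lipschitz, vanishes on $\Sigma$ and is
positive in the interior of $\Omega$. The same item and the convexity of $K_r$ show,
by the Arzel\`a-Ascoli theorem, that the infimum is attained when $f(y)<T$. A curve
that attains it will be called \emph{optimal}.

Let $\gamma\colon[0,t]\to\Omega'$ be an admissible curve that ends at an interior
point $y$ of $\Omega$. Then
\begin{equation}\label{outside}
\gamma(0)\notin\Omega\quad\Longrightarrow\quad f(y)<t .
\end{equation}
To see this, restrict $\gamma$ to a slightly shorter interval $[0,\tilde t\,]$, and
left translate it so that it ends at $y$. The new curve still starts outside
$\Omega$. Now replace the part before its last intersection with $\Sigma$ by a
constant curve.

\begin{lemma}\label{cover}
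$t_1:=\max_\Omega f<T$.
\end{lemma}

\begin{proof}
Suppose $f(y)=T$. For every $\mu$ and every $t<T$, the curve
$r\mapsto y\,\xi_t(\mu)^{-1}\xi_r(\mu)$, $r\in[0,t]$, is admissible by
Lemma~\ref{convex}, and it ends at $y$. So its lift backwards from $y$ cannot reach
$\Sigma$. Letting $t\to T$, we see that all the curves $y\,\xi_r(\mu)$, $r\in[0,T]$,
lift to $\Omega$. Their initial points define a lift to $\Omega$ of the sphere $yS$.
Move this sphere vertically until it first touches $\Sigma$. At the contact point it
lies on the mean convex side of $\Sigma$. By the maximum principle, $\Sigma$ is a left
translation of $S$, contrary to our assumption.
\end{proof}

For $p\in\Sigma$, let $F(p,\cdot)$ be the ray that starts at $p$ with the outer
conormal of $\Sigma$. In other words, we left translate $S$ so that it is tangent to
$\Sigma$ at $p$ with the same outer normal, and we follow the translated ray.

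\begin{lemma}\label{pmp}
An optimal curve that starts at $p\in\Sigma$ is an arc of the ray $F(p,\cdot)$.
\end{lemma}

\begin{proof}
This is an elementary case of the Pontryagin maximum principle. Let
$\gamma\colon[0,t]\to\Omega$ be optimal, and put $V=-\dot\gamma$. Let $\mu$ be the
right invariant form that agrees with the outer conormal at $p$. Take any measurable
$\tilde V$ with $\tilde V(r)\in K_r$. For small $\kappa\geq0$, let $\gamma_\kappa$ be
the admissible curve with velocity $-V-\kappa(\tilde V-V)$ that ends at $\gamma(t)$.
By \eqref{outside}, $\gamma_\kappa(0)\in\Omega$. Hence
\[
0\geq\mu\Bigl(\frac{d}{d\kappa}\Big|_{\kappa=0}\gamma_\kappa(0)\Bigr)
=\int_0^t\mu_{\gamma(r)}\bigl(\tilde V(r)-V(r)\bigr)\,dr,
\]
where the equality uses the right invariance of $\mu$. So $V(r)$ maximizes
$\mu_{\gamma(r)}$ in $K_r$ for almost every $r$.

This condition determines $\gamma$. Indeed, write $\mu_{\gamma(r)}=(h(r),k)$. By
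\eqref{right}, $k$ is constant and $\dot h=-2ikV_h$. As $K_r$ is rotationally
invariant, $V_h$ is a real multiple of $h$ whenever $h\neq0$. So $|h|$ is constant.
Thus, for all but finitely many $r$, the covector $(h,k)$ points to a regular point of
$\Pi_r$, and its maximizer is unique. This maximizer has the form
$(\chi(r)h,V_3(r))$, where $\chi$ and $V_3$ depend only on $r$, $|h|$ and $k$. So $h$
solves a prescribed linear ODE, and $V$ is determined. By item~(3) of
Lemma~\ref{convex}, the ray $F(p,\cdot)$ satisfies the same condition.
\end{proof}

To deal with the cut locus, we use the following standard facts about subanalytic
sets and maps with relatively compact graphs, see \cite{vm}. This class is closed
under Boolean operations, projections and composition, and it contains the bounded
derivatives of its members. Its maps do not increase dimension, and its surjective
maps have subanalytic sections. A subanalytic map on a three-dimensional domain is
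$C^2$ outside a closed subanalytic set of dimension at most two, and such a set has
finite area. Finally, in an analytic chart, a subanalytic function has a uniformly
bounded number of intervals of monotonicity along coordinate lines. In particular,
bounded subanalytic functions have bounded variation.

The surface $\Sigma$ is analytic, and $\xi$, $\Pi_t$ and $Y$ are defined by finitely
many analytic equations and inequalities on compact sets. Let $\mathcal{D}$ be the
compact set of pairs $(p,t)\in\Sigma\times[0,t_1]$ such that the ray from $p$ stays in
$\Omega$ up to time $t$. Near each point of $\mathcal D$, the rays are described in
finitely many charts of $\Omega'$. So $\mathcal{D}$ and $F|_{\mathcal{D}}$ are
subanalytic. By Lemmas~\ref{cover} and~\ref{pmp},
\[
f(y)=\min\{t:\ (p,t)\in\mathcal{D},\ F(p,t)=y\}.
\]
Hence $f$ is subanalytic, and there is a subanalytic map $y\mapsto p(y)$ with
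$F(p(y),f(y))=y$.

The function $\nu$ is not constant, since it vanishes at a maximum of $\re x$ and does
not vanish at a maximum of $z$. So the set where $\nu\in\{0,\pm1\}$ has dimension at
most one. Also, each ray passes from a cap to the belts at most once. We can
therefore remove from $\Omega$ a closed subanalytic set of dimension at most two, so
that on the remaining open subset $\Omega^*$ of the interior of $\Omega$:
\begin{enumerate}[$\bullet$]
\item $f$ and $p$ are $C^2$, and $0<|\nu(p(y))|<1$;
\item at time $f(y)$, the ray from $p(y)$ is in the interior of a cap or in the
interior of a belt. We call $y$ a \emph{cap point} or a \emph{belt point} accordingly.
\end{enumerate}
For $y\in\Omega^*$, the map $F$ is smooth near $(p(y),f(y))$ and has the right inverse
$(p,f)$. So it is a local diffeomorphism there, and $f(F(p,t))=t$ nearby.

\begin{lemma}\label{barrier}
Let $y$ be an interior point of $\Omega$, and let $\mu$ be the right invariant form
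that agrees with the outer conormal at $p(y)$.
\begin{enumerate}[(1)]
\item Near $y$, the set $\{f<f(y)\}$ contains a smooth domain that has $y$ on its
boundary, with tangent half-space $\{\mu_y>0\}$.
\item If $y\in\Omega^*$, then $-df_y$ is the positive multiple of $\mu_y$ that lies
in $\Pi_{f(y)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\tilde y$ near $y$, left translate the optimal ray by $\tilde yy^{-1}$. By
\eqref{outside}, $f(\tilde y)<f(y)$ whenever $\tilde yy^{-1}p(y)\notin\Omega$. Locally,
this condition describes a right translation of the exterior of $\Omega$, which
proves (1). If $y\in\Omega^*$, it follows that $-df_y$ is a non-negative multiple of
$\mu_y$. The multiple is fixed by $df(\partial F/\partial t)=1$ and item~(3) of
Lemma~\ref{convex}.
\end{proof}

Thus $Y=Y(f,-df)$ is a well-defined, bounded, subanalytic vector field of class $C^1$
on $\Omega^*$.

\begin{proposition}\label{div}
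At cap points, $\dv Y=1$. At belt points $\dv Y\geq1$, and equality does not hold on
any non-empty open set of belt points.
\end{proposition}

\begin{proof}
We may assume that $\nu(p(y))>0$, and write $\Sigma$ near $p(y)$ as a graph $z=U(x)$
with slope $g$.

\medskip
{\bf Step 1:} \emph{Cap points.}

\smallskip
Near a cap point the rays are vertical, and $\ell(f)=U(x)-z$. In the volume preserving
coordinates $(x,\ell)$, the last component of $Y$ is $-(g,1)(Y)$. By \eqref{Ycap},
\[
(g,1)(Y)=\frac18\Bigl(3W-\frac{\ve^2}W\Bigr)-\frac{\la m}4 .
\]
Here $g$ and $W$ depend only on $x$, while $u,m,D$ depend only on $\ell$, and $\la$ is
constant. Moreover $d(\la m)/d\ell=2m'/(1-m')=(1-2mu)/D$. Using \eqref{cmc} and
$\dv(-ig)=\curl g$, we obtain
\[
\dv Y=\frac3{8D}(2+4mu)+\frac{1-2mu}{4D}=1 .
\]

\medskip
{\bf Step 2:} \emph{A formula at belt points.}

\smallskip
Let $y$ be a belt point and $t=f(y)$. After a left translation, we can assume that the
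optimal ray is one of the curves $\xi_r(\mu)$. Then $f$ and $f_0$ have the same value
and the same differential at $y$. We write $\xi_r(n)$ for the ray with momentum
$(n,1)$, and $\eta_r(n)$ for its horizontal coordinate. The level set $\{f=t\}$ is
parameterized by $F(\cdot,t)$, whose horizontal coordinate is
\[
x_t=c+\eta_t(n),
\]
with $c,n$ as in Lemma~\ref{center}. By Lemma~\ref{barrier}, its slope at this point is
the slope of $L_t$ at $\xi_t(n)$.

Let $\widehat M$ and $M_t$ be the Jacobian matrices at $y$ of the slopes of the graphs
$\{f=t\}$ and $L_t$. Put $B=\partial\eta_t/\partial n$. Then
\[
\partial x_t=\partial c+B\,\partial n,\qquad \widehat M\,\partial x_t=M_tB\,\partial n,
\]
and $J:=\det\partial x_t\neq0$. It follows that
$M_t^{-1}(\widehat M-M_t)=-\partial c\,(\partial x_t)^{-1}$. On $L_t$ we have $n=g-2ix$
and $\curl g=2$, so $B^{-1}$ is the transpose of $M_t$.

Let $A$ be the Hessian of $f_0-f$ at $y$. Both functions solve $\Phi(f,-df)=1$, so the
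kernel of $A$ contains $\partial\Phi/\partial P$. Hence
$A=\sum_l\pm\,\omega_l\otimes\omega_l$ for certain covectors $\omega_l$ tangent to
$\Pi_t$. By the chain rule,
\[
\dv Y-\dv Y_0=\sum_l\pm\,\omega_l\bigl(dY(\omega_l)\bigr).
\]
Let $g_l$ be the variation of slope that corresponds to $\omega_l$, so that
$M_t^{-1}g_l$ is the corresponding variation of $x$ along $L_t$. Write
$-df_y=k\,(g,1)$, where $k>0$. On the common tangent plane of the two level sets,
$\omega_l$ restricts to $k\langle g_l,dx\rangle$, and $A$ restricts to
$k(\widehat M-M_t)$. Thus $\widehat M-M_t=k\sum_l\pm\,g_l\otimes g_l$. Now
Lemma~\ref{ident} gives, for some $\beta>0$,
\[
\dv Y-1=\beta\tr\bigl(G\,M_t^{-1}(\widehat M-M_t)B\bigr)
=-\beta\tr\bigl(G\,\partial c\,(\partial x_t)^{-1}B\bigr).
\]
Multiply by $J$, and use $\adj\partial x_t=\adj\partial c+\adj\partial n\,\adj B$ and
item~(2) of Lemma~\ref{center}. We get
\[
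J\,(\dv Y-1)=-\beta\,\det\partial c\;\bigl(\tr(GB)-2W^3\det B\bigr).
\]
By \eqref{slope}, $\eta_t(n)=e^{i\de}\sin\de\cdot n$, where $\de$ is a function of
$s=|n|$. Therefore
\[
\tr(GB)=W^2\frac{d}{ds}(s\sin\de\cos\de)+\ve^2\sin\de\cos\de
=\frac{W^3}s\frac{d}{ds}\Bigl(\frac{s^2\sin\de\cos\de}W\Bigr).
\]
The function in the last bracket is $R/q$, and $2s\det B=dR/ds$ by \eqref{equiv}. We
arrive at
\begin{equation}\label{key}
J\,(\dv Y-1)=\frac{\beta W^3}s\;\frac{d}{ds}\Bigl[R\Bigl(\frac1q-1\Bigr)\Bigr]\;
(-\det\partial c).
\end{equation}
The derivative in \eqref{key} is positive by \eqref{signs}.

\medskip
{\bf Step 3:} \emph{At belt points, $J>0$.}

\smallskip
Let $n$ vary near its value at $p(y)$. The admissible curve
$r\mapsto y\,\xi_t(n)^{-1}\xi_r(n)$ ends at $y$ at time $t$. By \eqref{outside}, its
initial point $\Gamma(n)=y\,\xi_t(n)^{-1}\xi_0(n)$ lies in $\Omega$. The right invariant
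form with momentum $(n,1)$ annihilates the derivatives of both $\xi_t(n)$ and $\xi_0(n)$.
Hence the conormal of $S$ at $\xi_0(n)$, left translated to $\Gamma(n)$, annihilates the
derivatives of $\Gamma$.

Up to a constant, the horizontal coordinate of $\Gamma$ is $\phi=\eta_0-\eta_t$. If
$\cot\de_S=W$, then $\phi=(e^{i\de_S}\sin\de_S-e^{i\de}\sin\de)\,n$, and so
\[
|\phi|=s\sin(\de_S-\de)=\sqrt R\;\frac W{\sqrt{1+W^2}}\Bigl(\frac1q-1\Bigr).
\]
By \eqref{signs} and \eqref{equiv}, $\det(\partial\phi/\partial n)>0$. So $\Gamma$
parameterizes a graph, whose slope at $\Gamma(n)$ is $\frac{W+i}{W-i}\,n$. The Jacobian
matrix $M_\Gamma$ of this slope with respect to the horizontal coordinate has positive
determinant, again by \eqref{equiv}.

This graph lies below $\Sigma$ and touches it at $p(y)$. So, with $M=\partial g$, the
symmetric matrix $M_\Gamma-M$ is positive semidefinite. Finally $x_t=x-\phi(n)$, which
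gives $\partial x_t=I-M_\Gamma^{-1}M$ and
\[
J=\det(M_\Gamma-M)/\det M_\Gamma\geq0 .
\]
Since $J\neq0$, Step 3 is proved.

\medskip
By \eqref{key}, Step 3 and item~(1) of Lemma~\ref{center}, we have $\dv Y\geq1$ at belt
points. If equality held on an open set, then $\det\partial c$ would vanish on its image
under the submersion $p$. By Lemma~\ref{center}, $\Sigma$ would then be a left
translation of $S$.
\end{proof}

\section{The proof of Theorem~\ref{main}.}\label{sec:proof}

Suppose that $\Sigma$ is not a left translation of $S$, and let $f$ and $Y$ be as in
Section~\ref{sec:time}. Both $P=-df$ and $Y$ have bounded variation. They are $C^1$
outside a closed set of finite area, so their derivatives have no Cantor part
\cite[Proposition~3.92]{afp}. Let $\mathcal{C}$ be the jump set of $P$ in the interior of
$\Omega$, with unit normal $N_{\mathcal C}$. Let $P_\pm\in\Pi_f$ be the one-sided
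approximate limits of $P$, where $N_{\mathcal C}$ points to the positive side. By the
continuity of $Y(t,P)$, the field $Y$ jumps only on $\mathcal C$, with limits
$Y_\pm=Y(f,P_\pm)$. The divergence theorem for fields of bounded variation reads
\begin{equation}\label{green}
\int_\Sigma\langle Y,N\rangle=\int_{\Omega^*}\dv Y
+\int_{\mathcal{C}}\langle Y_+-Y_-,N_{\mathcal C}\rangle .
\end{equation}

We first compute the left-hand side. Let $y\in\Omega^*$ tend to a point $p\in\Sigma$ with
$\nu(p)>0$. Then $f(y)\to0$, and the optimal ray to $y$ has length at most
$2C\sqrt{f(y)}$. So $p(y)\to p$, and eventually $y$ is a cap point. As
$\de(f(y))\to0$, formula \eqref{Ycap} gives
\[
Y\to\Bigl(\frac{3g}{8W},\frac{\ve^2}{4W}\Bigr),\qquad
\langle Y,N\rangle\to\frac{3|g|^2+2\ve^2}{8W^2}=\frac{3-\nu^2}8 .
\]
The same limit for $\langle Y,N\rangle$ holds where $\nu<0$. By Lemma~\ref{mink}, the
left-hand side of \eqref{green} equals $\Vol(\Omega)$.

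Next let $y\in\mathcal{C}$. The blow-up of the Lipschitz function $f-f(y)$ at $y$ is a
continuous function with differentials $-P_+$ and $-P_-$ on two complementary
half-spaces. So it is either the minimum or the maximum of the linear functions $-P_+$
and $-P_-$. By item~(1) of Lemma~\ref{barrier}, it is non-positive on the half-space
$\{\mu_y>0\}$. If it were the maximum, then both $P_+$ and $P_-$ would be positive
multiples of $\mu_y$. As both lie on $\Pi_{f(y)}$, they would be equal, which is
impossible. Hence the blow-up is the minimum, that is, $P_+-P_-$ is a positive multiple
of $\langle N_{\mathcal C},\cdot\rangle$. By Proposition~\ref{monotone}, the last
integrand in \eqref{green} is non-negative, and it is positive wherever $P_+$ and $P_-$
lie on opposite disks.

Since $\dv Y\geq1$ by Proposition~\ref{div}, equation \eqref{green} now forces
$\dv Y=1$ on $\Omega^*$, and it forces the integral over $\mathcal{C}$ to vanish. By
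Proposition~\ref{div} again, there are no belt points. Thus at every point of $\Omega^*$
the covector $P$ lies on the upper disk, where $\partial f/\partial z<0$, or on the
lower disk, where $\partial f/\partial z>0$. Both cases occur on sets of positive volume,
because $f$ vanishes on $\Sigma$ and so $\int_\Omega\partial f/\partial z=0$. As $\Omega$
is connected, these two sets have a common reduced boundary of positive area in the
interior of $\Omega$. At almost every point of it, $P_+$ and $P_-$ lie on opposite disks.
So the integral over $\mathcal{C}$ is positive. This contradiction proves
Theorem~\ref{main}. \qed

\begin{proof}[Proof of Corollary~\ref{cyl}]
We return to general values of $H>0$ and $\tau$. By \eqref{sphere} and scaling, the upper
half of $S_H$ is a graph over a disk of radius $1/H$. Suppose $1/H>\sqrt2/\tau$. Center
this graph on the axis of the cylinder, place it above the surface, and lower it until
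the first contact. The contact occurs at an interior point of the graph. By the maximum
principle the surface is a translation of $S_H$, which does not fit in the cylinder.
Hence $H\geq\tau/\sqrt2$, and Theorem~\ref{main} applies.
\end{proof}

\begin{remark}\label{limit}
The identities in Lemmas~\ref{center} and~\ref{ident} hold for every $\ve>0$, and we have
not tried to find the smallest $\ve$ for which Proposition~\ref{monotone} is true.
However, that proposition is false for small $\ve$. At the north pole of $\Pi_{T/3}$ we
have $u=1/\ve$ and $Y_3=\frac14(\ve-(1+\ve^2)m)$, where $m$ is of order $\ve^{2/3}$ as
$\ve\to0$. So $Y_3<0$ there, and the inequality fails for the two poles. A proof of the
conjecture for all $H$ will therefore need a further idea.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ar} U. Abresch and H. Rosenberg, \emph{Generalized Hopf differentials},
Mat. Contemp. 28 (2005), 1--28.

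\bibitem{al} A. D. Alexandrov, \emph{Uniqueness theorems for surfaces in the large I},
Vestnik Leningrad Univ. 11 (1956), 5--17.

\bibitem{afp} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation
and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{br} F. Brock, \emph{Continuous Steiner-symmetrization}, Math. Nachr. 172 (1995),
25--48.

\bibitem{bu} A. Bueno, \emph{Invariant $\lambda$-translators in the Heisenberg group},
arXiv:2606.31641.

\bibitem{ckl} W.-C. Chen, W.-T. Kao and C.-K. Lien, \emph{Stable rigidity in the
Heisenberg groups}, arXiv:2610.03900.

\bibitem{dm} B. Daniel and P. Mira, \emph{Existence and uniqueness of constant mean
curvature spheres in $\mathrm{Sol}_3$}, J. Reine Angew. Math. 685 (2013), 1--32.

\bibitem{vm} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal
structures}, Duke Math. J. 84 (1996), 497--540.

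\bibitem{em} J. M. Espinar and P. Mira, \emph{The isoperimetric problem in the Riemannian
Heisenberg 3-space}, arXiv:2611.08309.

\bibitem{fm} I. Fern\'andez and P. Mira, \emph{Constant mean curvature surfaces in
3-dimensional Thurston geometries}, Proceedings of the International Congress of
Mathematicians, Hyderabad, 2010; arXiv:1004.4752.

\bibitem{hlmg} Y. He, H. Li, H. Ma and J. Ge, \emph{Compact embedded hypersurfaces with
constant higher order anisotropic mean curvatures}, Indiana Univ. Math. J. 58 (2009),
853--868.

\bibitem{hk} E. Heintze and H. Karcher, \emph{A general comparison theorem with
applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. 11
(1978), 451--470.

\bibitem{lm} J. Liu and X. Ma, \emph{Embedded constant mean curvature tori in hemispheres
of Berger spheres}, arXiv:2609.23484.

\bibitem{mmpr1} W. H. Meeks III, P. Mira, J. P\'erez and A. Ros, \emph{Constant mean
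curvature spheres in homogeneous three-spheres}, arXiv:1308.2612.

\bibitem{mmpr2} W. H. Meeks III, P. Mira, J. P\'erez and A. Ros, \emph{Constant mean
curvature spheres in homogeneous three-manifolds}, arXiv:1706.09394.

\bibitem{mpt} W. H. Meeks III, J. P\'erez and G. Tinaglia, \emph{Constant mean curvature
surfaces}, arXiv:1605.02512.

\bibitem{mr} S. Montiel and A. Ros, \emph{Compact hypersurfaces: the Alexandrov theorem
for higher order mean curvatures}, in Differential Geometry, Pitman Monogr. Surveys Pure
Appl. Math. 52 (1991), 279--296.

\bibitem{rr} M. Ritor\'e and C. Rosales, \emph{Area-stationary surfaces in the Heisenberg
group $\mathbb{H}^1$}, Adv. Math. 219 (2008), 633--671.

\bibitem{to} P. Tomter, \emph{Constant mean curvature surfaces in the Heisenberg group},
Proc. Sympos. Pure Math. 54, Part 1 (1993), 485--495.

\end{thebibliography}

\end{document}
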